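\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\half}{[\tfrac12]}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

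\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{The $\eta$-periodic homotopy groups of motivic spaces away from $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the unstable $\eta$-periodic homotopy groups of motivic spaces after inverting $2$, over any field $\kk$ of characteristic $0$. If $X$ is defined over $\QQ$, is simply connected, and has contractible birational localization, then the $m$-th group is the tensor product of the Witt ring of $\kk$ with the conjugation-invariant part of $\pi_{m+1}(X(\CC),X(\RR))\half$. The case of an arbitrary connected space reduces to the simply connected, birationally trivial one. The computation rests on an unstable form of Morel's splitting into plus and minus parts, which also reconstructs the homotopy theory of these spaces from the theory over $\kk(\sqrt{-1})$ and ordinary topology. We work out the answer for motivic spheres, split simply connected groups, and the $\AA^1$-homology of rational varieties.
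\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a pointed motivic space $X$ over a field $\kk$, let $\pi_{m+n\alpha}X$ be the group of pointed homotopy classes of maps from $S^{m+n\alpha}=(S^1)^{\wedge m}\wedge\Gm^{\wedge n}$ to $X$. The Hopf map $\eta\colon\AA^2\smallsetminus0\to\PP^1$ exists before any stabilization, so for $m\ge2$ we may form the \emph{$\eta$-periodic homotopy groups}
\[
  \pi_m^\eta X:=\colim\bigl(\pi_{m+\alpha}X\xrightarrow{\eta}\pi_{m+2\alpha}X\xrightarrow{\eta}\pi_{m+3\alpha}X\xrightarrow{\eta}\cdots\bigr).
\]
They record the part of the $m$-th homotopy sheaf of $X$ that persists in all large weights.

The stable versions of these groups are well understood. Following work of Andrews--Miller \cite{AM} over $\CC$ and Guillou--Isaksen \cite{GI} over $\RR$, Ormsby and R\"ondigs \cite{OR} computed them for the sphere spectrum over fields of finite cohomological dimension and level at most four. They conjectured the general answer, and Bachmann and Hopkins \cite{BH} proved it in characteristic not $2$. Away from $2$ there is a formula for every spectrum. Morel observed that $\mathrm{SH}(\kk)\half$ is the product of a plus part, where $\eta$ is zero, and a minus part, where $\eta$ is invertible. Bachmann \cite{Bac}, extending \cite{ALP}, identified the minus part with sheaves of spectra on the space of orderings of $\kk$. Thus a spectrum $E$ over $\QQ$ has
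\[
  \pi_m^\eta(E_\kk)\half\cong W(\kk)\otimes\pi_m(E(\RR))\half,
\]
where $W(\kk)$ is the Witt ring.

This formula is false for spaces. The real points of $\SL_2$ form a circle up to homotopy, yet Asok and Fasel found Witt groups in the second homotopy sheaf of $\SL_2$ \cite{AF14}; see also \cite{AF15,Du}. Computations of this kind reach only the first few homotopy sheaves. The rational calculations of Asok--Fasel--Hopkins \cite{AFH} cover all degrees, but assume that $\kk$ is not formally real, in which case $\pi^\eta_*X\half=0$. Asok, Bachmann, Elmanto and Hopkins \cite{ABEH} showed that inverting $\rho\colon S^0\to\Gm$ on a connected space recovers its real points. Stably, and away from $2$, inverting $\rho$ is the same as inverting $\eta$. The example of $\SL_2$ shows that unstably it is not.

We show that the complex points account for the entire difference. Call $X$ \emph{birationally trivial} if it becomes contractible when dense open immersions are inverted. Examples are rational varieties, all spaces of the form $\Gm\wedge Y$, and classifying spaces of connected split groups. Put $\kk'=\kk[t]/(t^2+1)$, with Galois group $C_2$.

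\begin{mainthm}[see Theorem \ref{thm:groups}]
Let $X$ be a pointed, simply connected, birationally trivial motivic space over $\QQ$, and let $\kk$ be a field of characteristic $0$. For all $m\ge2$,
\[
  \pi_m^\eta(X_\kk)\half\cong W(\kk)\otimes\pi_{m+1}\bigl(X(\CC),X(\RR)\bigr)\half^{C_2},
\]
where $C_2$ acts by complex conjugation. For all $n\ge1$ this group is the kernel of the split surjection
\[
  \pi_{m+n\alpha}(X_\kk)\half\longrightarrow\pi_{m+n\alpha}(X_{\kk'})\half^{C_2}.
\]
\end{mainthm}

Theorem \ref{thm:groups} also treats spaces that are defined only over $\kk$. By Corollary \ref{cor:all}, every connected motivic space has the same $\eta$-periodic groups as a functorially associated simply connected, birationally trivial one. So away from $2$ the $\eta$-periodic homotopy groups of all connected motivic spaces are reduced to topology. We do not treat the prime $2$; see Remark \ref{rmk:two}.

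The Main Theorem comes from a fracture square (Theorem \ref{thm:fracture}), which is the unstable replacement for Morel's splitting. The two parts no longer form a product: they are glued along the homotopy fixed points $X(\CC)^{hC_2}$. Theorem \ref{thm:reconstruct} upgrades the square to an equivalence of $\infty$-categories. Over $\RR$ it says that, with $2$ inverted, a simply connected birationally trivial motivic space is the same thing as a complex one $Y$ with a descent datum, together with an \emph{arbitrary} simply connected topological space over $Y(\CC)^{hC_2}$.

In Section \ref{sec:comp} we make the answer explicit. All odd-primary homotopy groups of the classical spheres occur. For instance,
\[
  \pi_m^\eta(\SL_2)\half\cong W(\kk)\otimes\pi_{m+1}(S^2)\half,\qquad \pi_m^\eta(\SL_{2n+1})\half=0,
\]
and the groups of $\Sp_{2n}$ and $E_8$ are governed by the symmetric spaces $\Sp(n)/\mathrm U(n)$ and $E_8/\mathrm{Ss}(16)$.

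Our external inputs are Morel's structure theorems \cite{Mor} and the main theorem of \cite{ABEH}. The idea of gluing an \'etale theory to a real \'etale one is Scheiderer's \cite{Sch}, and Elmanto and Shah \cite{ES} developed it for motivic spectra. That transfers appear in positive weight before $\Gm$ is inverted is a theme of Levine's \cite{Lev}, and the collapse map in Lemma \ref{lem:h} is Morel's transfer. The new step is to show that the obstruction to Galois descent along $\kk'/\kk$ has only a real \'etale part and a birational part, and to eliminate the second by Weil restriction.

\section{Plus and minus parts of homotopy sheaves}\label{sec:sheaves}

This section compares $\eta$-periodization with Galois descent for a single homotopy sheaf. Throughout, $\kk$ has characteristic $0$, $\Sm_\kk$ is the category of smooth quasi-projective $\kk$-schemes, and $\Spc(\kk)$ is the $\infty$-category of $\AA^1$-invariant Nisnevich sheaves of spaces on it. Connectivity refers to the Nisnevich homotopy sheaves $\upi_mX$. We call a strictly $\AA^1$-invariant sheaf of abelian groups a \emph{strict sheaf}. We use the following results of Morel \cite{Mor}; see also \cite{Bac24}.

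\begin{enumerate}[(M1)]
\item Strict sheaves form an abelian category, closed under filtered colimits, whose inclusion into Nisnevich sheaves is exact. If $X$ is pointed and connected, then $\upi_mX$ is strict for $m\ge2$, and for $m=1$ if it is abelian. The Postnikov truncations and connective covers of $X$ are motivic spaces. Motivic localization preserves connectivity.
\item The contraction $M\mapsto M_{-1}=\underline{\mathrm{Hom}}_*(\Gm,M)$ is exact on strict sheaves. If $X$ is pointed and connected, so is $\Omega_{\Gm}X$, and $\upi_m\Omega_{\Gm}X=(\upi_mX)_{-1}$. Hence $\pi_{m+n\alpha}X=(\upi_mX)_{-n}(\kk)$.
\item For $n\ge1$ and $n'\ge0$, stabilization identifies $[S^{2+n'\alpha},S^{2+n\alpha}]$ with $K^{MW}_{n-n'}(\kk)$.
\item The cohomology $H^*(U,M)$ of a strict sheaf is computed by the Rost--Schmid complex. Its $j$-th term is a sum of twists of $M_{-j}(\kk(x))$, over the points $x$ of codimension $j$.
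\end{enumerate}

A simply connected space is \emph{local} if its homotopy sheaves are $\ZZ\half$-modules. Every pointed simply connected $X$ has a localization $X\to X\half$ which tensors its homotopy sheaves with $\ZZ\half$ \cite[\S4.3]{AFH}.

Let $M$ be a strict sheaf of $\ZZ\half$-modules. Since $M_{-n}(U)=[S^{2+n\alpha}\wedge U_+,K(M,2)]$, the elements $h=1+\langle-1\rangle$, $\eta$ and $\rho=[-1]$ of $K^{MW}_*(\kk)$ give natural operators
\[
  h\colon M_{-n}\to M_{-n},\qquad \eta\colon M_{-n}\to M_{-n-1},\qquad \rho\colon M_{-n-1}\to M_{-n}\qquad(n\ge1).
\]
The operator $\rho$ is induced by inserting $-1$ into a smash factor. Choosing a different factor changes it by a unit, which will not matter. By (M3), $h$ commutes with $\eta$ and $\rho$, we have $h^2=2h$ and $h\eta=0$, and both $\eta\rho$ and $\rho\eta$ are unit multiples of $h-2$. In particular $h/2$ is idempotent. Define
\[
  M^-:=\ker(h\colon M_{-1}\to M_{-1}).
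\]

\begin{lemma}\label{lem:eta}
For $n\ge1$, the operators $\eta$ and $\rho$ restrict to isomorphisms between the kernels of $h$ on $M_{-n}$ and on $M_{-n-1}$. The colimit of the $M_{-n}$ along $\eta$ is $M^-$.
\end{lemma}
\begin{proof}
On the kernels of $h$, both composites of $\eta$ and $\rho$ are unit multiples of $2$. The complementary summand is the image of $h$, and $\eta$ kills it.
\end{proof}

If $-1$ is a square in $\kk$, then $h=2$, $\kk$ has no orderings, and all our results are trivial. We therefore assume that $\kk'$ is a field. Write $p\colon Z=\Spec\kk'\to\Spec\kk$, so that $p_*p^*M(U)=M(U\times Z)$. Because $p$ is finite, $p_*$ is exact on Nisnevich sheaves and commutes with homotopy sheaves. Hence
\[
  M^+:=(p_*p^*M)^{C_2}
\]
is a direct summand of the strict sheaf $p_*p^*M$, and is itself strict.

\begin{lemma}\label{lem:h}
If $M$ vanishes on $\kk'$-schemes, then $h=0$ on $M_{-1}$.
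\end{lemma}
\begin{proof}
The polynomial $t^2+1$ defines a self-map of $\PP^1$ fixing $\infty$. It is $\AA^1$-homotopic to $t^2$, so its degree is $h$. It carries $\PP^1\smallsetminus Z$ into $\PP^1\smallsetminus0$, and therefore factors as
\[
  \PP^1\longrightarrow\PP^1/(\PP^1\smallsetminus Z)\longrightarrow\PP^1/(\PP^1\smallsetminus0)\simeq\PP^1.
\]
By purity the middle term is $\PP^1\wedge Z_+$. Smashing with $S^1\wedge U_+$ and mapping to $K(M,2)$, we find that the action of $h$ on $M_{-1}(U)$ factors through $M_{-1}(U\times Z)=0$.
\end{proof}

\begin{prop}\label{prop:sheaf}
The natural map $u\colon M\to M^+$ induces a split exact sequence
\[
  0\to M^-\to M_{-1}\to(M^+)_{-1}\to0,
\]
and $h$ acts as $2$ on $(M^+)_{-1}$.
\end{prop}
\begin{proof}
The last claim holds because $\langle-1\rangle=1$ over $\kk'$. If $U$ is a $\kk'$-scheme, then $U\times Z=U\sqcup U$ with $C_2$ exchanging the two copies, so $u$ is an isomorphism on $U$. By Lemma \ref{lem:h}, $h$ annihilates the contractions of $\ker u$ and $\operatorname{coker}u$. It also acts as $2$ on $(\operatorname{coker}u)_{-1}$, which is therefore zero. Moreover $(\ker u)_{-1}\subset M^-$. The opposite inclusion holds because $h$ is invertible on $(M^+)_{-1}$. The idempotent $h/2$ splits the sequence.
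\end{proof}

To pass from sheaves to spaces we need a standard fact about homotopy fixed points.

\begin{lemma}\label{lem:fixed}
Let $Y$ be a pointed, simply connected, local object of a Postnikov complete $\infty$-topos, with a pointed $C_2$-action. Then $Y^{hC_2}$ is simply connected, $\pi_m(Y^{hC_2})=(\pi_mY)^{C_2}$, and $\tau_{\le n}(Y^{hC_2})=(\tau_{\le n}Y)^{hC_2}$.
\end{lemma}
\begin{proof}
For a $\ZZ\half[C_2]$-module $N$ we have $K(N,n)^{hC_2}=K(N^{C_2},n)$. Apply $(-)^{hC_2}$ to the equivariant fiber sequences $\tau_{\le n}Y\to\tau_{\le n-1}Y\to K(\pi_nY,n+1)$. By induction the $(\tau_{\le n}Y)^{hC_2}$ form a Postnikov tower with the stated homotopy. Its limit is $Y^{hC_2}$.
\end{proof}

\begin{defn}
For a pointed, simply connected, local $X\in\Spc(\kk)$, set
\[
  X^+:=(p_*p^*X)^{hC_2},\qquad X^-:=\fib(X\to X^+).
\]
\end{defn}

The Nisnevich $\infty$-topos is Postnikov complete, so $X^+$ is simply connected and $\upi_m(X^+)=(\upi_mX)^+$. As in the proof of Proposition \ref{prop:sheaf}, $X^-$ is contractible on $\kk'$-schemes.

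\section{Real and birational realizations}\label{sec:real}

We will study $X^-$ by means of two functors, which have the same formal properties.

\begin{defn}
A \emph{realization} is a functor $\lambda\colon\Spc(\kk)\to\cT$ to a Postnikov complete $\infty$-topos which preserves colimits and finite products.
\end{defn}

\begin{prop}\label{prop:real}
Let $\lambda$ be a realization. On pointed spaces:
\begin{enumerate}[(a)]
\item $\lambda$ preserves fiber sequences with connected base;
\item $\lambda$ preserves $n$-connectedness for $n\ge0$;
\item $\lambda(X\half)\simeq(\lambda X)\half$ if $X$ is simply connected;
\item $\lambda(Y^{hC_2})\simeq(\lambda Y)^{hC_2}$ if $Y$ is simply connected and local, with a pointed $C_2$-action.
\end{enumerate}
\end{prop}
\begin{proof}
Let $F\to E\to B$ be a fiber sequence with $B$ connected, and put $G=\Omega B$. Then $E\to B$ is the map of bar constructions $F/\!\!/G\to{*}/\!\!/G$. This holds in Nisnevich sheaves, and hence in $\Spc(\kk)$, since all the terms are motivic spaces. So $\lambda G$ is a group object, and $\lambda E\to\lambda B$ is $\lambda F/\!\!/\lambda G\to{*}/\!\!/\lambda G$. In an $\infty$-topos this map has fiber $\lambda F$. This proves (a). It also shows that $\lambda B$ is connected with $\Omega\lambda B=\lambda\Omega B$, and (b) follows by induction.

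For (c) and (d), using Lemma \ref{lem:fixed}, we must show that the maps
\[
  \pi_m(\lambda X)\half\to\pi_m\lambda(X\half)\half\leftarrow\pi_m\lambda(X\half),\qquad
  \pi_m\lambda(Y^{hC_2})\to(\pi_m\lambda Y)^{C_2}
\]
are isomorphisms. By (a) and (b), $\pi_m\lambda X=\pi_m\lambda\tau_{\le n}X$ for $n\ge m$, and the fiber sequences $K(\upi_nX,n)\to\tau_{\le n}X\to\tau_{\le n-1}X$ give long exact sequences after applying $\lambda$. Both $(-)\half$ and $(-)^{hC_2}$ are compatible with these towers. The five lemma therefore reduces us to Eilenberg--Mac\,Lane spaces; for (d) we use (c) to see that taking invariants is exact.

The functor $N\mapsto\pi_m\lambda K(N,n)$ preserves finite products, so it is additive. It also preserves filtered colimits. Hence it commutes with inverting $2$, and with splitting a $\ZZ\half[C_2]$-module into eigenspaces.
\end{proof}

Our first realization takes values in sheaves on the space $\Sper\kk$ of orderings of $\kk$. This space is profinite, so $\Shv(\Sper\kk)$ is Postnikov complete and global sections commute with homotopy groups.

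\begin{theorem}[{\cite[Theorem 1.1]{ABEH}}]\label{thm:ABEH}
Extension from the small real \'etale site identifies $\Shv(\Sper\kk)$ with the full subcategory of motivic spaces satisfying real \'etale descent. If $Y$ is such a space and is pointed, then $\rho^*\colon\Omega_{\Gm}Y\to Y$ is an equivalence. The real \'etale localization of a pointed connected motivic space $X$ is
\[
  X[\rho^{-1}]=\colim(X\xrightarrow{\rho}\Gm\wedge X\xrightarrow{\rho}\Gm^{\wedge2}\wedge X\to\cdots).
\]
\end{theorem}

Let $\iota\colon\Shv(\Sper\kk)\to\Spc(\kk)$ be the resulting embedding and $r$ its left adjoint. Real \'etale covers are stable under base change, so $r$ preserves finite products and is a realization. By construction it commutes with extension of the base field. We have $(\iota T)(\Spec\kk)=\Gamma(\Sper\kk,T)$. Since $\kk'$-schemes have empty real spectrum, $\iota T$ is contractible on them.

\begin{lemma}\label{lem:iota}
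A pointed connected $Y$ for which $\rho^*\colon\Omega_{\Gm}Y\to Y$ is an equivalence lies in the image of $\iota$. If $T$ is pointed, simply connected and local, then so is $\iota T$.
\end{lemma}
\begin{proof}
The map $Y\to Y[\rho^{-1}]$ is a $\rho$-local equivalence between $\rho$-local objects, hence an equivalence. For the second claim, let $E$ be the double bar construction on $\Omega^2\iota T=\iota\Omega^2T$, formed in $\Spc(\kk)$. It is simply connected by (M1), and $rE\simeq T$. Hence $\iota T\simeq E[\rho^{-1}]$ is simply connected. It is local because multiplication by $2$ is an equivalence on $\Omega^2T$.
\end{proof}

Define the \emph{complex points} of $X$ to be $cX:=r(p_*p^*X)$. This object has a $C_2$-action and receives an invariant map from $rX$.

Let $\cP_\Sigma(\Sm_\kk)$ be the $\infty$-category of presheaves taking finite disjoint unions to products. It is freely generated by $\Sm_\kk$ under sifted colimits. The functor $p_*$ on these presheaves preserves sifted colimits, and sends a smooth $\kk'$-scheme $V$ to its Weil restriction $RV$; compare \cite[\S3]{norms}.

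\begin{lemma}\label{lem:betti}
If $X$ is defined over $\QQ$, then $r(X_\kk)\to c(X_\kk)$ is equivariantly equivalent to the map of constant sheaves given by the Betti realizations $X(\RR)\to X(\CC)$.
\end{lemma}
\begin{proof}
Both $r$ and $p_*p^*$ commute with field extension, so we may take $\kk=\QQ$. Then $\Sper\kk$ is a point. A real \'etale cover induces a surjective local homeomorphism on real points, so real Betti realization factors through $r$. The resulting endofunctor of the $\infty$-category of spaces preserves colimits and the point, so it is the identity. Thus $rX=X(\RR)$.

Now write the presheaf $X$ as a sifted colimit of smooth schemes $V$. Then $p_*p^*X$ is the colimit of the $R(V_{\kk'})$. We have $R(V_{\kk'})(\RR)=V(\CC)$, naturally, equivariantly and compatibly with the maps from $V(\RR)$. Passing to the colimit gives the claim.
\end{proof}

The second realization is birational localization; see \cite{KS,Mai} for background. Let $\Bir(\kk)\subset\cP_\Sigma(\Sm_\kk)$ consist of the presheaves that invert dense open immersions. Equivalently, it is the presheaf $\infty$-topos on the localization of the category of connected smooth varieties at nonempty open immersions.

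Such a presheaf is a motivic space. It is a Nisnevich sheaf because in a distinguished square over a connected base, either the open immersion and its pullback are both dense, or the \'etale map is an isomorphism. For $\AA^1$-invariance, factor the identity of $\PP^1$ through the exceptional curve of $\mathrm{Bl}_0\AA^2$. Once $\mathrm{Bl}_0\AA^2\to\AA^2$ is inverted, this identity factors through a point. Hence $U\times\AA^1\to U\times\PP^1\to U$ become equivalences.

Write $b\colon\Spc(\kk)\to\Bir(\kk)$ for the left adjoint to the inclusion. Dense open immersions are stable under products with smooth schemes, so $b$ preserves finite products and is a realization. We say that $X$ is \emph{birationally trivial} if $bX\simeq *$. Rational varieties are birationally trivial. In particular $\Gm$ is, and so is every $\Gm\wedge Y$.

The homotopy sheaves of a pointed object of $\Bir(\kk)$ are computed sectionwise, so their contractions vanish. Conversely, if $B$ is strict and $B_{-1}=0$, then (M4) shows that $K(B,n)\in\Bir(\kk)$.

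\begin{lemma}\label{lem:bir}
Let $X$ be a pointed motivic space.
\begin{enumerate}[(a)]
\item Suppose that $X$ is birationally trivial and $(n-1)$-connected, with $n\ge1$ and $\upi_nX$ abelian. If $B$ is a strict quotient of $\upi_nX$ with $B_{-1}=0$, then $B=0$.
\item If $\rho^*\colon\Omega_{\Gm}X\to X$ is an equivalence, then $X$ is birationally trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the map $X\to K(B,n)$ factors through $bX\simeq*$, and it is surjective on $\upi_n$. In (b), an inverse of $\rho^*$ is adjoint to a retraction of $\rho\wedge X\colon X\to\Gm\wedge X$.
\end{proof}

\begin{prop}\label{prop:weil}
The functors $p^*$ and $p_*$ preserve birationally trivial spaces.
\end{prop}
\begin{proof}
The functor $p^*$ preserves colimits, dense open immersions and the point, which settles that case.

For $p_*$, regard $b$ as a functor on $\cP_\Sigma$. Let $S$ be the class of dense open immersions. It is closed under finite disjoint unions, so $\Bir(\kk')=\cP_\Sigma(\Sm_{\kk'}[S^{-1}])$. Weil restriction preserves dense open immersions, as one sees after base change to $\kk'$, where $RV$ becomes the product of $V$ and its conjugate. Thus $V\mapsto b(RV)$ factors through $\Sm_{\kk'}[S^{-1}]$. It extends to a functor $w\colon\Bir(\kk')\to\Bir(\kk)$ preserving sifted colimits.

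The functors $bp_*$ and $wb$ preserve sifted colimits and agree on representables, so they are equivalent. If $bY\simeq*$, then $bp_*Y\simeq w(*)\simeq b(R\Spec\kk')\simeq*$.
\end{proof}

\section{The fracture square}\label{sec:fracture}

We can now identify $X^-$ and deduce our main results. Let $\cM(\kk)$ be the $\infty$-category of pointed motivic spaces over $\kk$ which are simply connected, local and birationally trivial.

\begin{theorem}\label{thm:fracture}
Let $X\in\cM(\kk)$. Then $X^-$ is simply connected, satisfies real \'etale descent, and has $\upi_m(X^-)\cong(\upi_mX)^-$ for $m\ge2$. There is a natural cartesian square
\[
\begin{tikzcd}
X\rar\dar & \iota(rX)\dar\\
(p_*p^*X)^{hC_2}\rar & \iota\bigl((cX)^{hC_2}\bigr).
\end{tikzcd}
\]
\end{theorem}

\begin{proof}
We first show that $X^-$ is birationally trivial and simply connected. The space $p_*p^*X$ is birationally trivial by Proposition \ref{prop:weil}. By Proposition \ref{prop:real}(d) so is $X^+$, and by Proposition \ref{prop:real}(a) so is $X^-$. The space $X^-$ is connected, and $\upi_1X^-$ is the cokernel of $\upi_2X\to(\upi_2X)^+$. This cokernel has zero contraction by Proposition \ref{prop:sheaf}, so it vanishes by Lemma \ref{lem:bir}(a).

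Next we show that $\rho^*\colon\Omega_{\Gm}X^-\to X^-$ is an equivalence. Let $D$ be its fiber, and put $N_m=\upi_mX^-$. The $N_m$ are $\ZZ\half$-modules that vanish on $\kk'$-schemes. By Lemmas \ref{lem:h} and \ref{lem:eta}, the maps
\begin{equation}\label{eq:rho}
  \rho\colon(N_m)_{-2}\longrightarrow(N_m)_{-1}
\end{equation}
are isomorphisms. This has two consequences.

First, by (M2), $\rho^*$ is an equivalence for the space $\Omega_{\Gm}X^-$. That space is therefore birationally trivial by Lemma \ref{lem:bir}(b). Since $X^-$ is connected and birationally trivial, Proposition \ref{prop:real}(a) shows that $D$ is birationally trivial.

Second, $\Omega_{\Gm}X^-$ and $X^-$ are simply connected, so $D$ is connected with abelian $\upi_1$. Contracting the long exact sequence of $D\to\Omega_{\Gm}X^-\to X^-$ and using \eqref{eq:rho} gives $(\upi_mD)_{-1}=0$ for all $m\ge1$.

Lemma \ref{lem:bir}(a) now shows, by induction on $m$, that $\upi_mD=0$ for all $m$. Thus $D\simeq*$ and $\rho^*$ is an equivalence. By Lemma \ref{lem:iota}, $X^-\simeq\iota rX^-$.

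It follows that $N_m\cong(N_m)_{-1}$. By Proposition \ref{prop:sheaf}, the contracted long exact sequence of $X^-\to X\to X^+$ breaks into short exact sequences, and these identify $(N_m)_{-1}$ with $(\upi_mX)^-$.

Finally, Proposition \ref{prop:real}(a) and (d) give a fiber sequence
\begin{equation}\label{eq:rfib}
  rX^-\longrightarrow rX\longrightarrow rX^+\simeq(cX)^{hC_2}.
\end{equation}
The square in the statement is obtained by applying the unit $\mathrm{id}\to\iota r$ to $X\to X^+$. The induced map on vertical fibers is the equivalence $X^-\to\iota rX^-$. Since $X^+$ is connected, the square is cartesian.
\end{proof}

\begin{remark}
Over $\RR$, evaluating the square on a smooth variety $U$ gives a local--global principle:
\[
  \Map(U,X)\simeq\Map(U_\CC,X_\CC)^{hC_2}\times_{\Map(U(\RR),\,X(\CC)^{hC_2})}\Map(U(\RR),X(\RR)).
\]
If $\kk$ is not formally real, the right-hand column of the square is contractible, and $X$ satisfies Galois descent along $\kk'/\kk$.
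\end{remark}

For a pointed motivic space $X$, let $\Theta X$ be the fiber of $rX\to cX$, with its $C_2$-action.

\begin{theorem}\label{thm:groups}
Let $X$ be a pointed, simply connected, birationally trivial motivic space over a field $\kk$ of characteristic $0$. For $m\ge2$ there is a natural isomorphism
\[
  \pi_m^\eta X\half\cong\Gamma\bigl(\Sper\kk,\ \pi_m(\Theta X)\half^{C_2}\bigr),
\]
and for $n\ge1$ there is a natural decomposition
\[
  \pi_{m+n\alpha}X\half\cong\pi_{m+n\alpha}(X_{\kk'})\half^{C_2}\oplus\pi_m^\eta X\half.
\]
If $X$ is obtained by base change from a space $X_0$ over $\QQ$ satisfying the same hypotheses, then
\[
  \pi_m^\eta X\half\cong W(\kk)\otimes\pi_{m+1}\bigl(X_0(\CC),X_0(\RR)\bigr)\half^{C_2}.
\]
\end{theorem}

\begin{proof}
Contraction and $p_*p^*$ commute with inverting $2$. By Proposition \ref{prop:real}(c), so do $b$, $r$ and $c$. We may therefore assume that $X\in\cM(\kk)$. The decomposition then follows from Lemma \ref{lem:eta} and Proposition \ref{prop:sheaf}, applied to $M=\upi_mX$.

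By Lemma \ref{lem:eta} and Theorem \ref{thm:fracture},
\[
  \pi_m^\eta X=(\upi_mX)^-(\kk)\cong(\upi_mX^-)(\kk)\cong\Gamma(\Sper\kk,\pi_mrX^-).
\]
The fiber sequence \eqref{eq:rfib} maps invariantly to $\Theta X\to rX\to cX$. Take $C_2$-invariants in the long exact sequence of the latter. Lemma \ref{lem:fixed} and the five lemma give $\pi_mrX^-\cong\pi_m(\Theta X)^{C_2}$, which proves the first formula.

If $X=(X_0)_\kk$, then Lemma \ref{lem:betti} shows that $\pi_m\Theta X$ is the constant sheaf with value $\pi_{m+1}(X_0(\CC),X_0(\RR))$. Signatures identify $W(\kk)\half$ with the ring of continuous functions $\Sper\kk\to\ZZ\half$ \cite[Chapter VIII]{Lam}. Hence the constant sheaf on a $\ZZ\half$-module $A$ has global sections $W(\kk)\otimes A$. This gives the last formula.
\end{proof}

The hypotheses can be arranged without changing the groups that we want to compute.

\begin{corollary}\label{cor:all}
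Let $X$ be any pointed connected motivic space, with universal cover $\widetilde X$, and put $X^\flat=\fib(\widetilde X\to b\widetilde X)$. Then $X^\flat$ is simply connected and birationally trivial, and $(\upi_mX^\flat)_{-1}\cong(\upi_mX)_{-1}$ for $m\ge2$. Consequently
\[
  \pi_m^\eta X\half\cong\Gamma\bigl(\Sper\kk,\ \pi_m(\Theta X^\flat)\half^{C_2}\bigr).
\]
\end{corollary}
\begin{proof}
By Proposition \ref{prop:real}, $b\widetilde X$ is simply connected, and $X^\flat$ is connected and birationally trivial. The homotopy sheaves of $b\widetilde X$ have zero contraction, which gives the isomorphism on contractions. The sheaf $\upi_1X^\flat$ is a quotient of $\upi_2b\widetilde X$, so it vanishes by Lemma \ref{lem:bir}(a). Now apply Theorem \ref{thm:groups}.
\end{proof}

\begin{remark}
In general one cannot replace $X^\flat$ by $X$. Over $\QQ$, the space $X=S^2\wedge Z_+$ is birational, so $\pi_*^\eta X=0$. But $X(\RR)=*$ and $X(\CC)=S^2\vee S^2$, and $\pi_3(S^2\vee S^2)\half^{C_2}\ne0$.
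\end{remark}

The fracture square has a converse. Let $\cM(\kk')^{hC_2}$ be the $\infty$-category of objects $Y\in\cM(\kk')$ equipped with a Galois descent datum. For such $Y$, the sheaf $cY:=r(p_*Y)$ has a $C_2$-action. Let $\cG(\kk)$ be the $\infty$-category of triples $(Y,T,f)$, where $Y\in\cM(\kk')^{hC_2}$, $T$ is a pointed, simply connected, local sheaf on $\Sper\kk$, and $f\colon T\to(cY)^{hC_2}$ is a pointed map.

\begin{theorem}\label{thm:reconstruct}
The functor $X\mapsto(p^*X,\ rX,\ rX\to(cX)^{hC_2})$ is an equivalence of $\infty$-categories $\cM(\kk)\simeq\cG(\kk)$.
\end{theorem}

\begin{proof}
The functor $p^*\colon\Spc(\kk)_*\to\Spc(\kk')_*^{hC_2}$ has the right adjoint $jY=(p_*Y)^{hC_2}$. Since $p^*$ preserves limits and $p^*p_*Y$ is coinduced, $p^*jY\simeq Y$. Let $Y\in\cM(\kk')^{hC_2}$. Lemma \ref{lem:fixed} and Propositions \ref{prop:real} and \ref{prop:weil} show that $jY\in\cM(\kk)$ and $rjY\simeq(cY)^{hC_2}$.

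We claim that $A:=\pi_2rjY$ vanishes. By Lemma \ref{lem:iota}, $\iota K(A,2)$ is simply connected and local. It is also $2$-truncated, so it has the form $K(N,2)$, where $N$ vanishes on $\kk'$-schemes. The truncation $rjY\to K(A,2)$ is adjoint to a map $jY\to K(N,2)$. Let $B$ be the image of the induced map $\upi_2jY\to N$.

As $(jY)^+\simeq jY$, Proposition \ref{prop:sheaf} shows that $h=2$ on $B_{-1}$. By Lemma \ref{lem:h}, $h=0$ on $B_{-1}$. So $B_{-1}=0$, and $B=0$ by Lemma \ref{lem:bir}(a). Thus $jY\to K(N,2)$ is null. Hence so is the truncation, and $A=0$.

Given $(Y,T,f)\in\cG(\kk)$, form
\[
  P=jY\times_{\iota rjY}\iota T.
\]
By the claim, $E=\fib(f)$ is simply connected and local. There is a fiber sequence $\iota E\to P\to jY$. Its fiber lies in $\cM(\kk)$ by Lemmas \ref{lem:iota} and \ref{lem:bir}(b), so $P\in\cM(\kk)$ by Proposition \ref{prop:real}(a).

By construction, $(Y,T,f)\mapsto P$ is right adjoint to the functor in the statement. The unit is an equivalence by Theorem \ref{thm:fracture}. For the counit, $p^*\iota E\simeq*$ gives $p^*P\simeq Y$. Applying $r$ to the fiber sequence shows that $rP\to T$ is a map over the connected object $rjY$ which induces the identity on the fiber $E$. Hence $rP\simeq T$.
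\end{proof}

\section{Computations for spheres, groups and rational varieties}\label{sec:comp}

In this section $\kk$ is any field of characteristic $0$, and all spaces are obtained by base change from $\QQ$. Theorem \ref{thm:groups} turns each calculation into one in classical homotopy theory.

\begin{theorem}\label{thm:spheres}
For $a\ge2$, $q\ge1$ and $m\ge2$,
\[
  \pi_m^\eta(S^{a+q\alpha})\half\cong W(\kk)\half\otimes
  \begin{cases}
    \pi_m(S^a)\oplus\pi_{m+1}(S^{a+q})&\text{if $q$ is even,}\\
    \pi_m(S^a)&\text{if $q$ is odd and $a$ is even,}\\
    \pi_m(S^a)\oplus\pi_{m+1}(S^{2a+2q-1})&\text{if $q$ and $a$ are odd.}
  \end{cases}
\]
\end{theorem}
\begin{proof}
The real and complex points are $S^a$ and $S^d$ with $d=a+q$, and conjugation has degree $(-1)^q$ on $S^d$. The inclusion is null, so there are split exact sequences
\[
  0\to\pi_{m+1}(S^d)\to\pi_{m+1}(S^d,S^a)\to\pi_m(S^a)\to0.
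\]
After inverting $2$, averaging makes the splitting equivariant. It remains to find the invariants in $\pi_*(S^d)\half$.

If $q$ is even, the action is trivial. Let $q$ be odd. If $d$ is odd, then $S^d\half$ is an $H$-space, and a map of degree $-1$ acts by $-1$. If $d$ is even, Serre's decomposition \cite{Ser} reads
\[
  \pi_j(S^d)\half\cong\pi_{j-1}(S^{d-1})\half\oplus\pi_j(S^{2d-1})\half.
\]
The first summand consists of suspensions, and a map of degree $-1$ acts on it by $-1$. The second consists of composites with the Whitehead square, and is fixed.
\end{proof}

In the stable range only $\pi_m(S^a)$ remains, in agreement with the odd-primary part of the answer in \cite{OR,BH}. For $\AA^3\smallsetminus0=S^{2+3\alpha}$ and $m=3$ we obtain $W(\kk)\half$, in agreement with \cite{AF15}.

Now let $G$ be a split, semisimple, simply connected group, and let $BG$ be its motivic classifying space.

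\begin{theorem}\label{thm:G}
For $m\ge2$,
\[
  \pi_m^\eta(BG)\half\cong W(\kk)\otimes\pi_m\bigl(G(\CC)/G(\RR)\bigr)\half^{C_2}.
\]
If the Weyl group of $G$ contains $-1$, then $C_2$ acts trivially on the right. For $n\ge1$,
\[
  \pi_m^\eta(B\SL_{2n+1})\half=0,\qquad\pi_m^\eta(B\SL_{2n})\half\cong W(\kk)\otimes\pi_m(S^{2n})\half.
\]
\end{theorem}
\begin{proof}
Over every field, the rational points of $G$ are generated by root subgroups. So $G$ is $\AA^1$-connected and $BG$ is simply connected. The variety $G$ is rational, and realizations preserve bar constructions. Hence $BG$ is birationally trivial, and $\Theta BG$ is the fiber $G(\CC)/G(\RR)$ of $BG(\RR)\to BG(\CC)$. This proves the first formula.

Conjugation restricts to the Chevalley involution $\theta$ on a suitable maximal compact subgroup of $G(\CC)$. If $-1$ lies in the Weyl group, then $\theta$ is inner. So conjugation acts trivially on the homotopy groups of $BG(\CC)$, as it does on those of $BG(\RR)$. By the long exact sequence, the $(-1)$-eigenspace in $\pi_m(G(\CC)/G(\RR))\half$ vanishes.

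For $G=\SL_{2n+1}$ we have $G(\CC)/G(\RR)\simeq\mathrm{SU}(2n+1)/\mathrm{SO}(2n+1)$. Harris \cite{Har} proved that the map from this space to $\mathrm{SU}(2n+1)$ given by $g\mapsto g\theta(g)^{-1}$ is split injective on homotopy groups after inverting $2$. This map intertwines $\theta$ with inversion. So $\theta$ acts by $-1$, and there are no invariants. The last formula follows from the fiber sequence $\AA^{2n+1}\smallsetminus0\to B\SL_{2n}\to B\SL_{2n+1}$ and Theorem \ref{thm:spheres}.
\end{proof}

Since $\Omega BG\simeq G$ \cite{AHW}, this computes $\pi_m^\eta G\half=\pi_{m+1}^\eta BG\half$, and gives the examples in the introduction. For $\SL_2$ and $m=2$, the Witt group of \cite{AF14} is accounted for by the classical Hopf class in $\pi_3(S^2)$. The torsion in the higher groups produces vector bundles that neither complexification nor real points can see.

\begin{corollary}\label{cor:bundles}
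Let $n\ge3$, and let $Q$ be the real affine quadric $\sum_{i=0}^nx_iy_i=1$. In the group of oriented rank $2$ algebraic vector bundles on $Q$, the elements of odd order that become trivial over $\CC$ form a subgroup isomorphic to the odd torsion subgroup of $\pi_n(S^2)$. All of them are topologically trivial on $Q(\RR)$.
\end{corollary}
\begin{proof}
We have $Q\simeq S^{n+(n+1)\alpha}$. By affine representability \cite{AHW}, the group in question is $\pi_{n+(n+1)\alpha}B\SL_2$. By Theorems \ref{thm:groups} and \ref{thm:G}, after inverting $2$ the kernel of complexification is $\pi_n(S^2)\half$. Passing to torsion subgroups gives the first claim. The second holds because $Q(\RR)\simeq S^n$ and $\pi_nB\mathrm{SO}(2)=0$.
\end{proof}

For example, $\pi_6(S^2)=\ZZ/12$ gives such a bundle of order $3$ in dimension $13$.

For Morel's $\AA^1$-homology sheaves, no connectivity hypothesis is needed.

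\begin{theorem}\label{thm:homology}
Let $V$ be a smooth rational variety over $\QQ$ with a chosen rational point. For $m\ge0$,
\[
  \colim_n\widetilde{\mathbf H}^{\AA^1}_m(V_\kk)_{-n}(\kk)\half\cong W(\kk)\otimes H_{m+1}\bigl(V(\CC),V(\RR);\ZZ\half\bigr)^{C_2},
\]
where the colimit is taken along $\eta$.
\end{theorem}
\begin{proof}
In motivic spaces, put $X=\colim_j\Omega^j\bigl(K(\ZZ,j)\wedge S^2\wedge V\bigr)$. Then $X$ is simply connected and $\upi_{m+2}X=\widetilde{\mathbf H}^{\AA^1}_m(V)$. The $j$-th space being looped is $(j+1)$-connected, so by Proposition \ref{prop:real} every realization commutes with this construction. Applying this to $b$ shows that $X$ is birationally trivial. Applying it to the two Betti realizations gives $\pi_{m+3}(X(\CC),X(\RR))=H_{m+1}(V(\CC),V(\RR);\ZZ)$. Now use Theorem \ref{thm:groups}.
\end{proof}

For $V=\PP^2$ the right-hand side is $W(\kk)\half$ when $m=3$, and is zero otherwise. This class is purely unstable, since $\PP^2$ is a suspension of the cofiber of $\eta$ and so is stably $\eta$-periodically trivial.

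\begin{remark}\label{rmk:two}
Our argument inverts $2$ both to split off the kernel of $h$ and to control homotopy fixed points, and the conclusion fails without it. Over $\CC$ the real spectrum is empty, but $\pi_2^\eta(S^{2+\alpha})=W(\CC)=\ZZ/2$ by (M3). Stably, the $2$-primary groups are governed by connective Witt theory and an Adams operation \cite{OR,BH}. The present paper leaves their unstable counterparts undetermined.
\end{remark}

\end{document}
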